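\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\OT}{\tilde{\mathcal{O}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\epsilon}
\newcommand{\SC}{\textsc{Sparsest Cut}}
\newcommand{\SSE}{\textsc{Small Set Expansion}}
\newcommand{\Spread}{\textsc{Spread}}
\newcommand{\Evict}{\textsc{Evict}}
\newcommand{\problem}[4]{\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\textsc{#1}\hfill\textbf{Parameter:} #3\\ \textbf{Input:} #2\\ \textbf{Question:} #4
\end{minipage}}\end{center}}

\title{Finding Small Sparse Cuts Locally, Without the Cheeger Loss}
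\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \SSE{} and local graph partitioning when the output may be larger than the target set by a factor polynomial in $k$, the number of edges leaving the target. Our main result is that this slack removes almost all loss in sparsity. For every fixed $\eps>0$, the sparsity can be approximated within $1+\eps$ using a set that is $\OO(k^{2+2/\eps})$ times too large, and within $\OO(1/\eps)$ using a set that is $\OO(k^{1+\eps})$ times too large.

The algorithm is deterministic and local. It starts from one vertex of a target of volume $s$ and conductance $\phi$, and runs in time $s^{1+o(1)}\poly(k)$ whatever the size of the graph. To our knowledge, every earlier single-seed local algorithm either loses a square root in the conductance or assumes additional structure in the target. We also show that a local $(1+\eps)$-approximation needs $k^{\Omega(1/\eps)}$ queries.

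As corollaries, we obtain a $\polylog(k)$-approximation for \SSE{} in almost-linear time with constant size violation, which answers a question of Anand, Lee, Li and Saranurak (STOC'24), and a black-box reduction that replaces $n$ by $\poly(k)$ in approximation ratios for \SC{} and \SSE.
\end{abstract}

\section{Introduction}

For a set $S$ of vertices in a graph $G$, let $\delta(S)$ be the number of edges leaving $S$. The \emph{sparsity} of $S$ is $\delta(S)/|S|$, and its \emph{conductance} is $\delta(S)/\vol(S)$, where $\vol(S)$ is the sum of the degrees in $S$. \SC{} asks for the sparsest set with at most half of the vertices. \SSE{} asks for the sparsest set with at most $s$ vertices.

The known algorithms for \SSE{} lose in one of two ways. Those based on multicommodity flows or metrics lose a logarithmic factor. R\"acke's trees~\cite{Rac08} give an $\OO(\log n)$-approximation. Anand, Lee, Li and Saranurak~\cite{ALLS24} improved the ratio to $\OO(\log k)$, where $k$ is the number of edges cut by the optimum, with an output of size $\OO(s)$.

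Algorithms based on random walks lose a square root, as in Cheeger's inequality. Their advantage is that they are \emph{local}: given a typical vertex of the target, they run in time that depends mainly on the size of the target. Local partitioning was introduced by Spielman and Teng~\cite{ST13} and improved in~\cite{ACL06,AP09}. Building on~\cite{ABS15}, Oveis Gharan and Trevisan~\cite{OT12} and Kwok and Lau~\cite{KL12} showed that polynomial slack in the size removes all logarithms from this approach. From a target of volume $s$ and conductance $\phi$, they find a set of volume $\OO(s^{1+\eps})$ and conductance $\OO(\sqrt{\phi/\eps})$. The square root remains, so the approximation ratio is unbounded as $\phi\to0$.

This raises two questions. Can a local algorithm avoid the square root in every graph? And can any efficient algorithm, local or not, achieve a constant ratio when it has polynomial slack in the size? In this work we answer both questions positively with one algorithm.

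\subsection{Our results}

\paragraph{Small set expansion.} We use the formulation of~\cite{ALLS24}.

\problem{Small Set Expansion}{Graph $G$}{$\phi,s$}{Find a \emph{feasible} set, that is, a non-empty $S$ with $|S|\le s$ and $\delta(S)\le\phi|S|$.}

\begin{definition}
An $(\alpha,B)$-approximation for \SSE{} is an algorithm that, whenever a feasible set exists, returns a non-empty set $X$ with $\delta(X)\le\alpha\phi|X|$ and $|X|\le Bs$.
\end{definition}

\begin{theorem}\label{thm:main}
Fix $\alpha>1$ and $\beta>\frac{\alpha+1}{\alpha-1}$, and let $k$ be the least value of $\delta(S)$ over feasible sets. Then \SSE{} has a deterministic polynomial-time $\big(\alpha,\OO(\min\{k,s\}^{\beta})\big)$-approximation.
\end{theorem}

The two ends of this trade-off are a $(1+\eps,\OO(k^{2+2/\eps}))$-approximation and a $(1+3/\eps,\OO(k^{1+\eps}))$-approximation. Under the Small Set Expansion Hypothesis, the two factors cannot both be constant~\cite{RST12}.

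A recent preprint shows that \SC{} with edge capacities is NP-hard to approximate within any constant~\cite{OAI26}. In contrast, constant ratios are achievable when the optimal cut is polynomially unbalanced.

\begin{corollary}\label{cor:sc}
For $\alpha,\beta$ as above there is a constant $c>0$ and a polynomial-time algorithm that $\alpha$-approximates \SC{} whenever some optimal set has at most $cn^{1/(1+\beta)}$ vertices.
\end{corollary}

So the ratio is $\OO(1/\eps)$ if the optimal set has at most $n^{1/2-\eps}$ vertices, and $1+\eps$ if it has $n^{o(1)}$ vertices.

\paragraph{Local partitioning.} The algorithm behind Theorem~\ref{thm:main} reads only a small region around one vertex. Following the literature on local algorithms, we state this for conductance.

\begin{theorem}\label{thm:local}
Fix $\alpha>1$, $\beta>\frac{\alpha+1}{\alpha-1}$ and $\lambda\ge1$. There is a deterministic local algorithm with inputs $v,\phi,s$ and the following guarantee, where $k=\phi s\ge1$. Every set $S$ of volume at most $s$ and conductance at most $\phi$ has a non-empty subset $S'$ with $\vol(S')\ge(1-1/\lambda)\vol(S)$ such that, from every $v\in S'$, the algorithm finds a set $X\ni v$ with
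\[
\delta(X)\le\lambda\alpha\phi\cdot\vol(X)\qquad\text{and}\qquad\vol(X)=\OO(sk^\beta).
\]
The running time is $s^{1+o(1)}k^{2\beta+1}$.
\end{theorem}

For example, from half of the volume of $S$ we obtain conductance $7\phi$ and volume $\OO(sk^2)$. Compared with random walks, we pay a factor $\poly(k)$ in time and volume, and we do not guarantee that most of $X$ lies in $S$. The volume can be reduced to $6s$ if one accepts conductance $\OO(\phi\log k)$, and the algorithm remains local (Lemma~\ref{lem:small}).

For ratio $1+\eps$, the exponent of $k$ is $\OO(1/\eps)$. This order is optimal.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that for every $\eps\in(0,\frac16]$ there are parameters $\phi\ge\frac14$ and $s$, with $k=\phi s$ arbitrarily large, for which the following holds. Every randomized local algorithm that makes at most $k^{c/\eps}$ queries fails on some graph of maximum degree $4$ that contains a set $S$ of volume $s$ and conductance $\phi$. Namely, when vertex names and adjacency orders are random, from every seed in $S$ it finds a set of conductance at most $(1+\eps)\phi$ with probability less than $\frac12$.
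\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Source} & \textbf{Conductance} & \textbf{Volume} & \textbf{Local}\\ \hline
\cite{OT12,KL12} & $\OO(\sqrt{\phi/\eps})$ & $\OO(s^{1+\eps})$ & yes\\ \hline
\cite{Rac08} & $\OO(\phi\log n)$ & $s$ & no\\ \hline
\cite{ALLS24} (stated for sparsity) & $\OO(\phi\log k)$ & $\OO(s)$ & no\\ \hline
Theorem~\ref{thm:local} & $(1+\eps)\phi$ & $\OO(sk^{2+2/\eps})$ & yes\\ \hline
Theorem~\ref{thm:local} & $\OO(\phi/\eps)$ & $\OO(sk^{1+\eps})$ & yes\\ \hline
Lemma~\ref{lem:small} & $\OO(\phi\log k)$ & $6s$ & yes\\ \hline
\end{tabular}
\caption{Guarantees for a target of volume $s$ and conductance $\phi$, with $k=\phi s$.}
\end{table}

\paragraph{Applications.} The first open problem of~\cite{ALLS24} asks for a $\polylog(k)$-approximation for \SSE{} in almost-linear time. We give one.

\begin{theorem}\label{thm:fast}
Let $k$ be as in Theorem~\ref{thm:main}. There are randomized algorithms that, with high probability, give for \SSE{}
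\begin{enumerate}[(a)]
\item an $(\OO(\log k),12)$-approximation in time $\OT(m+nk^{\OO(1)})$;
\item an $(\OO(\log^2k\,(\log\log k)^3),12)$-approximation in time $m^{1+o(1)}$.
\end{enumerate}
\end{theorem}

The broader question in~\cite{ALLS24} is when a ratio in terms of $n$ can be replaced by one in terms of $k$. For both edge problems the replacement is automatic. In the \emph{weighted} version of either problem, parallel edges are allowed and sizes are measured by non-negative vertex weights.

\begin{theorem}\label{thm:transfer}
Let $g\ge1$ be non-decreasing with $g(n)=\OO(\log n)$. For every $\eps>0$ there is a constant $C$ such that the following hold in randomized polynomial time.
\begin{enumerate}[(a)]
\item A $g(n)$-approximation for weighted \SC{} gives a $(1+\eps)g((2k)^C)$-approximation for \SC, where $k$ is the size of an optimal cut.
\item A $(g(n),B)$-approximation for weighted \SSE{} gives a $\big((1+\eps)g((2k)^C),(1+\eps)B\big)$-approximation for \SSE.
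\end{enumerate}
\end{theorem}

\subsection{Technical highlight}

Our main tool is the \emph{local cover} (Theorem~\ref{thm:cover}). From a vertex $v$ we compute one set $A$ of size $s\cdot\poly(k)$ that works for all sets $S\ni v$ of size at most $s$ with $\delta(S)\le k$. The set $A$ need not contain $S$. It contains a piece $W$ of $S$ that can be detached from the rest of $S$ at a cost that is small compared with the share of $W$ in the boundary and size of $S$. If $S$ is a sparsest set, then $W$ is almost as sparse. Since the sparsest subset of $A$ can be found exactly with maximum flows~\cite{LR04}, no further rounding is needed.

We construct $A$ by growing a single-commodity flow geometrically. Several ingredients come from earlier work. Sinks at all vertices keep the flow local, as in~\cite{OZ14,HRW20}. Repeatedly multiplying the mass is an idea from capacity releasing diffusion~\cite{WFH17}. Deleting a saturated set and turning its boundary edges into sources resembles expander trimming~\cite{SW19}. The whole process can be viewed as a discrete relative of the weak inverse mean curvature flow~\cite{HI01}. What is new is a way of combining these steps so that each edge can remove only about one unit of mass from $S$ \emph{over the entire run}, together with a potential argument that exploits this.

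\subsection{Related work and connections to FPT algorithms}

\paragraph{Local algorithms beyond the square root.} Better guarantees were known when the target is well connected internally~\cite{ZLM13,OZ14,WFH17}, or when the algorithm is given a seed \emph{set} that already overlaps the target substantially~\cite{AL08,OZ14,FWY20}. Local connectivity algorithms~\cite{FNS20} find a set around $v$ with at most $k$ boundary edges. That set may be much smaller than the target, so it need not be sparse. Local random contraction~\cite{NS23} finds extreme sets, that is, sets all of whose non-empty proper subsets have a larger boundary. The tight sets of Section~\ref{sec:tight} are a relaxation of this notion.

\paragraph{Approximation in terms of other parameters.} Bansal et al.~\cite{BFK14} give an $\OO(\sqrt{\log n\log(n/s)})$-approximation for \SSE{} with constant size violation. Ratios in terms of $k$ are obtained in~\cite{ALLS24,ALLS25} through the sample sets of Feige and Mahdian~\cite{FM06}. We use a simple form of sample sets in the applications, but not in Theorems~\ref{thm:main} and~\ref{thm:local}.

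\paragraph{Connection to FPT algorithms.} \SSE{} can be solved exactly in time $2^{\OO(k\log k)}\poly(n)$~\cite{CKL21}, and a single-exponential algorithm is now known for \textsc{Minimum Bisection}~\cite{Kum26}. The proof of Theorem~\ref{thm:transfer} gives a form of preprocessing that complements these results. It reduces an instance to polynomially many instances on $\poly(k)$ vertices and loses only a factor $1+\eps$.

\section{Overview}

\subsection{What the cover must contain}

Let $S$ have sparsity $\phi$ and no sparser subset. For $W\subseteq S$, call an edge from $W$ to $S\setminus W$ an \emph{inner edge} of $W$, and an edge from $W$ to $V\setminus S$ an \emph{exit} of $W$. Suppose $W$ has $y$ inner edges and $x$ exits. Removing $W$ does not make $S$ sparser, so $x\le y+\phi|W|$. If $W$ is not $3\phi$-sparse, then also $3\phi|W|\le x+y$. Together these give $x+\phi|W|\le3y$.

So every piece of $S$ is either sparse, or has enough inner edges to pay for both its exits and its size.

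\subsection{Growing a flow}

We maintain an explored set $A$ and some mass on its outer neighbours. Two properties hold at the same time. The mass can be routed in $G-A$, with unit edge capacities, to sinks of capacity $\phi$ at the vertices. Also, every edge leaving $A$ has about one unit of mass at its outer end.

In each phase we multiply the mass by $1+\gamma$ and try to route it again. When this fails, we find a set whose outgoing edges are all saturated. We add that set to $A$ and move its mass across those edges.

Now follow the mass inside the unknown set $S$, and let $W=S\cap A$. An edge is deleted as soon as one of its ends joins $A$. So the total mass that $S$ has ever lost is at most about $x+\phi|W|$, while the mass it still holds is at least about $y$. If $W$ is not sparse, the mass held is therefore a constant fraction of the mass held plus the mass lost. Since the mass held is multiplied by $1+\gamma$, this sum grows by a factor $1+\Omega(\gamma)$ in each phase.

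The sum can never exceed $\OO(k)$, because $S$ has only $k$ exits and total sink capacity $k$. So $W$ becomes sparse within $\OO(\log k/\gamma)$ phases. At that point the total mass is $\poly(k)$, and so $|A|\le\poly(k)/\phi=s\cdot\poly(k)$.

Most of the mass may end up outside $S$. This does no harm, because mass inside $S$ keeps multiplying regardless of what happens outside.

\paragraph{Organization of the paper:} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:cover} constructs local covers. Section~\ref{sec:sse} derives Theorems~\ref{thm:main} and~\ref{thm:local} and proves the lower bound. Section~\ref{sec:apps} contains the applications, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries and notation}\label{sec:prelim}

The input graph $G=(V,E)$ is simple, undirected and connected, with $n$ vertices and $m$ edges. In \SSE{} we assume $s<n$, so $k\ge1$. In asymptotic bounds, $\log x$ means $\max\{1,\log_2x\}$.

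\paragraph{Cuts.} For disjoint sets $X,Y$, let $e(X,Y)$ be the number of edges between them. Write $\overline X=V\setminus X$, so that $\delta(X)=e(X,\overline X)$. A function on vertices is extended to sets by summation. To treat sparsity and conductance together, we fix a vertex weight $\pi$, which is either $\pi\equiv1$ or $\pi=\deg$. A set $X$ is \emph{$\phi$-sparse} if it is non-empty and $\delta(X)\le\phi\pi(X)$.

\paragraph{Flows.} A flow assigns values $f(x,y)=-f(y,x)$ to the two arcs of each edge $\{x,y\}$. We write $f(X,Y)$ for the sum over arcs from $X$ to $Y$. On a graph with $m'$ edges, cycles of positive flow can be cancelled in time $\OO(m'\log m')$, without increasing $|f|$ on any edge or changing the net flow at any vertex~\cite{ST83}. A minimum $s$-$t$ cut with polynomially bounded integer capacities can be found deterministically in time $m'^{1+o(1)}$~\cite{BCK23}.

\paragraph{Algorithms and runtime.} A local algorithm initially knows only its seed. A query returns the degree or the $i$-th neighbour of a known vertex, and the output must consist of known vertices. Numerical parameters are rationals with logarithmically many bits. The notation $\OT(x)$ hides factors polylogarithmic in $x$. Hidden constants may depend on the constants fixed in a statement.

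\section{Local covers for small cuts}\label{sec:cover}

The goal of this section is the following theorem.

\begin{theorem}[Local cover]\label{thm:cover}
Fix $\beta>b>0$. Let $v\in V$, $\psi>0$ and $K\ge m_0$ be given, where $m_0=\max\{1,\psi\pi(v)\}$, and put $M=K(K/m_0)^\beta$. A deterministic local algorithm computes a set $A$ with the following properties.
\begin{enumerate}
\item $\pi(A)=\OO(M/\psi)$.
\item For every $S\ni v$ with $\delta(S)+\psi\pi(S)\le K$, there is a set $W$ with $v\in W\subseteq S\cap A$ and
\begin{equation}\label{eq:cover}
b\cdot e(W,S\setminus W)<e(W,\overline S)+\psi\pi(W).
\end{equation}
\item The algorithm examines $m^*$ distinct edges, including all edges incident to $A$, and runs in time $\OT(M(m^*+1))$. If $\pi=\deg$, then $m^*=\OO(M/\psi)$. If $\pi\equiv1$ and $G$ is a union of $q$ forests, then $m^*=\OO(qM/\psi+qM)$.
\end{enumerate}
\end{theorem}

\subsection{The algorithm}

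\paragraph{Parameters.} For $\gamma\in(0,\frac12]$, let
\[
\eta=\gamma^2,\qquad\theta=(1-\eta)\Big(1+\frac{\gamma(1-\gamma)}{1+b}\Big).
\]
As $\gamma\to0$, the ratio $\ln\theta/\ln(1+\gamma)$ tends to $1/(1+b)$. So we can fix a rational constant $\gamma$ with $\theta^{1+\beta}\ge1+\gamma$. Let $J$ be the least integer with $\theta^Jm_0>2K$. Since $\theta\le2$,
\begin{equation}\label{eq:total}
m_0(1+\gamma)^J\le m_0(4K/m_0)^{1+\beta}=\OO(M).
\end{equation}

\paragraph{State.} The algorithm maintains a set $A$, a flow $f$ on $G-A$, and three numbers for each vertex $u\notin A$: its \emph{settled mass} $\mu(u)$, its \emph{pending mass} $\nu(u)$, and the amount $a(u)$ it has \emph{absorbed}. When $u$ joins $A$, the value $a(u)$ is kept unchanged. Initially $A=\emptyset$ and all values are zero. Only non-zero values are stored.

A vertex $u$ is \emph{full} if $a(u)=\psi\pi(u)$. An arc $(x,y)$ of $G-A$ is \emph{open} if $f(x,y)\le1-\eta$. We will maintain the following invariants.
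\begin{enumerate}[({I}1)]
\item $|f|\le1$ on every arc, and $a(u)=\mu(u)-\sum_{y\notin A}f(u,y)\in[0,\psi\pi(u)]$ for all $u\notin A$.
\item $0\le\nu(u)\le\gamma\mu(u)$ for all $u\notin A$.
\item For all $u\notin A$ we have $\mu(u)\ge(1-\eta)\,e(\{u\},A)$, and either $\mu(u)=0$ or $\mu(u)\ge1-\eta$.
\item Every vertex of $A$ is full.
\end{enumerate}
In words, (I1) says that $f$ routes the settled mass to sinks of capacity $\psi\pi$. The pending mass is still waiting to be routed.

\paragraph{Procedure $\Spread(u,z)$.} Run a depth-first search from $u$ along open arcs, with a budget of $z$. On first reaching a vertex $x$, raise $a(x)$ until $x$ is full or the budget is spent. Stop as soon as the budget is spent. Edges are examined one at a time, and an open arc to a new vertex is followed immediately.

When the search ends, update $f$ by sending to each reached vertex the amount by which its value $a$ was raised, from $u$ along the search tree. Add the total amount $t\le z$ to $\mu(u)$. The call \emph{succeeds} if $t=z$.

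Otherwise the call \emph{fails}, and returns the set $B$ of reached vertices. In this case
\begin{equation}\label{eq:closed}
\text{all vertices of $B$ are full, and $f(x,y)>1-\eta$ on every arc from $B$ to $V\setminus(A\cup B)$.}
\end{equation}
Indeed, none of these arcs was open, and the update changed $f$ only inside $B$.

\paragraph{Procedure $\Evict(B)$.} This is applied to a set $B$ that satisfies \eqref{eq:closed}. Cancel the cycles of positive flow inside $B$. We then construct a flow $g$ that carries the pending mass of $B$ along $f$. It satisfies $0\le g\le\gamma f$ on arcs with positive flow and tail in $B$, and it is zero on all other edges.

Process $B$ in topological order. By \eqref{eq:closed}, no flow enters $B$ from outside. So when we reach $x$, its incoming flow $g_{\rm in}(x)$ has been determined, and (I1) and (I2) give
\[
\nu(x)+g_{\rm in}(x)\le\gamma\big(\mu(x)+f_{\rm in}(x)\big)=\gamma\big(f_{\rm out}(x)+a(x)\big).
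\]
Distribute the amount $\nu(x)+g_{\rm in}(x)$ greedily over the outgoing arcs of $x$, up to $\gamma f$ on each. Discard what remains, which is at most $\gamma a(x)$.

Finally, for every arc $(x,y)$ from $B$ to $V\setminus(A\cup B)$, add $f(x,y)$ to $\mu(y)$ and $g(x,y)$ to $\nu(y)$. Then add $B$ to $A$.

\begin{center}\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm} \textsc{LocalCover}$(v,\psi,K)$
\begin{enumerate}
\item Call $\Spread(v,m_0)$. If it fails, return $V$.
\item Repeat the following \emph{phase} $J$ times.
\begin{enumerate}[(a)]
\item Set $\nu(u)\leftarrow\gamma\mu(u)$ for every $u\notin A$.
\item While some $u\notin A$ has $\nu(u)\ge\eta$: call $\Spread(u,\eta)$, subtract the amount $t$ from $\nu(u)$, and if the call failed with set $B$, call $\Evict(B)$.
\end{enumerate}
\item Return $A$.
\end{enumerate}
\end{minipage}}\end{center}

Suppose that Step 1 fails. All arcs were open, so the search reached every vertex and $\psi\pi(V)<m_0$. Then Theorem~\ref{thm:cover} holds with $A=V$ and $W=S$. From now on we assume that Step 1 succeeds.

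\begin{lemma}\label{lem:inv}
Invariants (I1)--(I4) hold after Step 1 and are preserved afterwards. If $A\ne\emptyset$, then $v\in A$.
\end{lemma}

\begin{proof}
In Step 1, either $v$ absorbs the whole budget, or $m_0=1$ and each arc receives at most one unit. Afterwards $\mu(v)=m_0\ge1$, so the invariants hold. Step 2(a) clearly preserves them.

A call $\Spread(u,\eta)$ adds at most $\eta$ to arcs that were open, and it changes $a$, $\mu$ and $f$ consistently. This preserves (I1). It raises $\mu(u)$, and $\nu(u)$ is lowered by at most $\eta$, which preserves (I2). Before the call $\nu(u)>0$, so $\mu(u)$ was already positive. Hence (I3) is preserved.

Consider $\Evict(B)$ and an arc $(x,y)$ leaving $B$. Deleting its edge raises the net outflow of $y$ by $f(x,y)$, and $\mu(y)$ rises by the same amount. This preserves (I1). The bound $g\le\gamma f$ preserves (I2), and \eqref{eq:closed} preserves (I3) and (I4).

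While $A=\emptyset$, only $v$ has positive mass. So the first failed search starts at $v$.
\end{proof}

\subsection{Size and running time}

\begin{lemma}
Properties 1 and 3 of Theorem~\ref{thm:cover} hold.
\end{lemma}

\begin{proof}
Summing (I1) gives $\mu(\overline A)=a(\overline A)\le a(V)$. So after Step 2(a), the total pending mass is at most $\gamma a(V)$. \Evict{} does not increase this total, and every increase of $a(V)$ in Step 2(b) is subtracted from it. Hence a phase multiplies $a(V)$ by at most $1+\gamma$. By \eqref{eq:total}, $a(V)=\OO(M)$ at all times. The set $F$ of full vertices therefore has $\pi(F)=\OO(M/\psi)$, and $A\subseteq F$ proves Property 1.

Each successful call to \Spread{} raises $a(V)$ by at least $\eta$, so there are $\OO(M)$ such calls. Let $Z$ be the set of vertices ever reached by a search. A search fills every vertex that it reaches, except possibly the last vertex of a successful search. So $|Z\setminus F|=\OO(M)$.

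A search examines edges only from full vertices. The other end of an examined edge lies in $Z$: either it is in $A$, or it is reached by the current search, or the arc is not open, in which case an earlier search used the edge. For $\pi=\deg$ this gives $m^*\le\vol(F)=\OO(M/\psi)$. For $\pi\equiv1$ and a union of $q$ forests, it gives $m^*\le q|Z|=\OO(qM/\psi+qM)$.

A successful call takes time $\OT(m^*+1)$. A failed call examines all edges incident to $B$, and together with \Evict{} it takes time $\OT(\vol(B))$. The sets $B$ are disjoint, so these costs sum to $\OT(m^*)$. By (I3), only $\OO(M)$ vertices have positive mass at any time, so each execution of Step 2(a) takes time $\OT(M)$. Finally, $J=\OO(\log M)$.
\end{proof}

All numbers that arise are integer combinations of $1$, $\eta$, $\psi$ and their products with $\gamma$, so their bit lengths stay logarithmic.

\subsection{The covering property}

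Fix $S\ni v$ with $\delta(S)+\psi\pi(S)\le K$. For $X\subseteq S$, define its \emph{leakage} by
\[
L(X)=e(X,\overline S)+\psi\pi(X).
\]
This function is additive over disjoint sets, and $L(S)\le K$. The key fact is that $S$ loses mass only when some of its vertices join $A$, and their leakage pays for the loss.

\begin{lemma}\label{lem:monotone}
During Step 2(b), the quantity $P=(\mu+\nu)(S\setminus A)+(1+\gamma)L(S\cap A)$ never decreases.
\end{lemma}

\begin{proof}
Moving an amount from $\nu(u)$ to $\mu(u)$ does not change $P$. So consider a call $\Evict(B)$, where $A$ denotes the set before the call. Put $B'=B\cap S$, $R=S\setminus(A\cup B)$ and $h=f+g$. Then $|h|\le1+\gamma$ on every arc. By (I1) and the construction of $g$, each $x\in B$ satisfies
\[
\mu(x)+\nu(x)\le\sum_{y\notin A}h(x,y)+(1+\gamma)\psi\pi(x).
\]
Sum this over $x\in B'$. The arcs inside $B'$ cancel, and the arcs from $B'$ to $\overline S\setminus A$ contribute at most $(1+\gamma)e(B',\overline S)$. Hence
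\[
(\mu+\nu)(B')\le h(B',R)+(1+\gamma)L(B').
\]
The call changes $P$ by exactly $-(\mu+\nu)(B')+h(B,R)+(1+\gamma)L(B')$. Since $h$ is positive on all arcs leaving $B$, we have $h(B,R)\ge h(B',R)$. So the change is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Only Property 2 remains. At the end of phase $j$, where $j=0$ refers to the end of Step 1, let
\[
W_j=S\cap A,\qquad y_j=\mu(S\setminus A),\qquad\Phi_j=y_j+(1+\gamma)L(W_j).
\]
Thus $\Phi_0=m_0$. We establish three inequalities.

First, summing (I1) over $S\setminus A$ gives $y_j\le L(S\setminus W_j)$. Therefore
\begin{equation}\label{eq:upper}
\Phi_j\le(1+\gamma)L(S)\le2K.
\end{equation}
Second, (I3) gives
\begin{equation}\label{eq:front}
y_j\ge(1-\eta)\,e(W_j,S\setminus W_j).
\end{equation}
Third, just after Step 2(a) of phase $j+1$ we have $P=\Phi_j+\gamma y_j$. At the end of that phase, every $u\notin A$ has $\nu(u)<\eta$. If $\nu(u)>0$, then $\mu(u)\ge1-\eta$ by (I2) and (I3). So $\mu(u)+\nu(u)\le\mu(u)/(1-\eta)$ for all $u\notin A$, which gives $P\le\Phi_{j+1}/(1-\eta)$ at that time. By Lemma~\ref{lem:monotone},
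\begin{equation}\label{eq:grow}
\Phi_{j+1}\ge(1-\eta)(\Phi_j+\gamma y_j).
\end{equation}

Suppose that none of $W_0,\dots,W_{J-1}$ satisfies \eqref{eq:cover}. For each $j<J$, inequality \eqref{eq:front} then gives $L(W_j)\le b\,y_j/(1-\eta)$. Since $(1+\gamma)/(1-\eta)=1/(1-\gamma)$,
\[
\Phi_j\le y_j\Big(1+\frac b{1-\gamma}\Big)\le y_j\cdot\frac{1+b}{1-\gamma}.
\]
Substituting this in \eqref{eq:grow} gives $\Phi_{j+1}\ge\theta\Phi_j$. Hence $\Phi_J\ge\theta^Jm_0>2K$, which contradicts \eqref{eq:upper}.

So some $W_j$ satisfies \eqref{eq:cover}. That inequality is strict, so $W_j\ne\emptyset$, and $v\in W_j$ by Lemma~\ref{lem:inv}. As $A$ only grows, $W_j$ is contained in the final set $A$.
\end{proof}

\section{\SSE{} and local partitioning via local covers}\label{sec:sse}

\subsection{Tight sets}\label{sec:tight}

We first identify the good seeds.

\begin{definition}
A non-empty set $S$ is \emph{$\phi$-tight} if $\delta(S)-\phi\pi(S)\le\delta(X)-\phi\pi(X)$ for all $X\subseteq S$.
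\end{definition}

\begin{lemma}\label{lem:tight}
Let $S$ be $\phi$-sparse and $\lambda\ge1$. Then $S$ contains a $\lambda\phi$-tight set $S'$ with $\pi(S')\ge(1-1/\lambda)\pi(S)$.
\end{lemma}

\begin{proof}
Let $S'$ minimize $\delta(X)-\lambda\phi\pi(X)$ over non-empty $X\subseteq S$. The minimum is at most $(1-\lambda)\phi\pi(S)\le0$, so $S'$ is $\lambda\phi$-tight. The minimum is also at least $-\lambda\phi\pi(S')$, which gives the bound on $\pi(S')$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Fix $\alpha>1$ and $\beta>\frac{\alpha+1}{\alpha-1}$. Let $v,\phi,s$ be given with $k=\phi s\ge1$ and $\pi(v)\le s$. One call to \textsc{LocalCover}, with $\psi=\Theta(\phi)$ and $M=\OO(k^{1+\beta})$, returns a set $A$ with
\[
\pi(A)=\OO(s\min\{k,s\}^\beta).
\]
If $v$ lies in a $\phi$-tight set $S$ with $\pi(S)\le s$, then there is an $\alpha\phi$-sparse set $W$ with $v\in W\subseteq S\cap A$.
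\end{lemma}

\begin{proof}
Choose $b$ with $\frac{\alpha+1}{\alpha-1}<b<\beta$. Then $b>1$ and $\frac{b+1}{b-1}<\alpha$, so there is a rational constant $\xi\in(0,1]$ with $\frac{b+1+2\xi}{b-1}\le\alpha$. Apply Theorem~\ref{thm:cover} with $\psi=\xi\phi$ and $K=2k$. We have $\max\{1,\xi\phi\}\le m_0\le K$, so $K/m_0=\OO(\min\{k,s\})$. This gives the bounds on $M$ and $\pi(A)$.

A $\phi$-tight set is $\phi$-sparse, so $\delta(S)+\psi\pi(S)\le K$. Let $W$ satisfy \eqref{eq:cover}, and write $x=e(W,\overline S)$ and $y=e(W,S\setminus W)$. Then $\delta(S\setminus W)=\delta(S)-x+y$. Tightness, applied to $X=S\setminus W$, gives
\[
x\le y+\phi\pi(W).
\]
Combining this with \eqref{eq:cover} gives $(b-1)y<(1+\xi)\phi\pi(W)$. Therefore
\[
\delta(W)=x+y\le2y+\phi\pi(W)\le\frac{b+1+2\xi}{b-1}\,\phi\pi(W)\le\alpha\phi\pi(W).\qedhere
\]
\end{proof}

\subsection{Algorithms}

Given $A$, we extract a sparse set as in Lang and Rao~\cite{LR04}. Contract $\overline A$ to a sink, using an isolated sink if $A=V$. Add a source joined to each $u\in A$ with capacity $\alpha\phi\pi(u)$, and force $v$ to the source side. The cut whose source side contains exactly $X\subseteq A$ has capacity $\delta(X)+\alpha\phi\pi(A\setminus X)$. So one minimum cut minimizes $\delta(X)-\alpha\phi\pi(X)$ over $v\in X\subseteq A$. It returns an $\alpha\phi$-sparse set whenever such an $X$ exists. We may assume that $\alpha$ is rational by decreasing it slightly.

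\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\pi=\deg$, and let $S'$ be the $\lambda\phi$-tight set from Lemma~\ref{lem:tight}. For $v\in S'$, apply Lemma~\ref{lem:kernel} with $\lambda\phi$ in place of $\phi$, and extract a $\lambda\alpha\phi$-sparse set $X\ni v$ from $A$. Here $\vol(A)$ and $m^*$ are $\OO(sk^\beta)$. The cover takes time $\OT(sk^{2\beta+1})$, and the minimum cut takes time $(sk^\beta)^{1+o(1)}$. We may assume $\phi\le1$, so $k\le s$, and the time bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:sc}]
Let $\pi\equiv1$. Try all vertices $v$ and all positive integers $k'\le m$ and $s'\le s$ with $k'/s'\le\phi$. For each choice, apply Lemma~\ref{lem:kernel} with parameters $k'/s'$ and $s'$, followed by the extraction step. Return the smallest $\alpha\phi$-sparse set found.

Let $S$ be feasible with $\delta(S)=k$. By Lemma~\ref{lem:tight} with $\lambda=1$, it contains a $(k/|S|)$-tight set. Take $v$ in that set, $k'=k$ and $s'=|S|$. This choice yields an $\alpha\phi$-sparse set of size $\OO(s\min\{k,s\}^\beta)$, which proves the theorem.

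For the corollary, try all $v,k',s'$, and return the sparsest set found that has at most $n/2$ vertices. If an optimal set has $s'\le cn^{1/(1+\beta)}$ vertices, the correct choice yields a set of size $\OO(s'^{1+\beta})$. This is at most $n/2$ when $c$ is small enough.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\ell=\lfloor1/(3\eps)\rfloor\ge2$. Take a connected cubic graph with $N$ vertices and girth $g=\Omega(\log N)$~\cite{ES63}, where $N\ge1/\eps$ is large. Replace each edge by a path with $\ell$ edges, and let $S$ be the resulting vertex set. Let $Q$ be the query budget. Attach pendant trees, deep enough that every vertex within distance $Q$ of $S$ has degree exactly $4$.

The set $S$ spans $3N\ell/2=|S|+N/2$ edges. So it has volume $s=4|S|$, boundary $k=2|S|-N\le N^2$, and conductance
\[
\frac14\le\phi=\frac12-\frac N{4|S|}\le\frac12\Big(1-\frac1{3\ell}\Big).
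\]
Hence $(1+\eps)\phi<\frac12$. A set $X$ of degree-$4$ vertices that spans a forest has $\delta(X)>2|X|$, so its conductance exceeds $\frac12$. A correct output must therefore contain a cycle, and all cycles lie in $S$.

Fix a seed $v\in S$ and let $r=\lfloor\ell g/2\rfloor-1$. The vertices within distance $r$ of $v$ span a tree. So a successful algorithm must see a vertex of $S$ at distance exactly $r$ from $v$.

Consider the following experiment. Run the algorithm from the root of the infinite $4$-regular tree, with random names and adjacency orders. Independently, mark a rooted copy of the ball of radius $r$ around $v$ in $G[S]$, embedding the children of each marked vertex uniformly at random. Until a marked vertex of depth $r$ is seen, this run has the same distribution as the run on $G$.

A marked vertex other than the root has at most two of its three children marked. So a fixed vertex of depth $r$ is marked with probability at most $(2/3)^{r-1}$. The vertices seen in the experiment do not depend on the marking. Hence the success probability is at most $Q(2/3)^{r-1}$. Since $r=\Omega(\eps^{-1}\log k)$, this is less than $\frac12$ for $Q=k^{c/\eps}$ and a small absolute constant $c$.
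\end{proof}

\section{Applications}\label{sec:applications}

Both applications concentrate the weight of a local cover on $\poly(k)$ terminals. We use the following simple form of the sample sets of~\cite{FM06,ALLS24}.

\begin{lemma}\label{lem:sample}
Let $H$ be a connected multigraph with root $r$ and non-negative vertex weights $\pi$, and let $\tau>0$. In linear time one can compute non-negative weights $w$ with the same total such that $w(r)\ge\pi(r)$, at most $1+\pi(V(H))/\tau$ vertices have $w>0$, and $|w(X)-\pi(X)|\le\tau\delta(X)$ for every $X\subseteq V(H)$.
\end{lemma}

\begin{proof}
Process a spanning tree from the leaves towards $r$. A non-root vertex keeps its current weight if that weight is at least $\tau$, and otherwise passes it to its parent. Less than $\tau$ weight crosses each edge.
\end{proof}

We call the vertices with $w>0$ \emph{terminals}.

\subsection{\SSE{} in almost-linear time}

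We first show how to remove the size violation locally. Inside the cover we use the standard method of spreading metrics~\cite{ENRS99} and region growing~\cite{GVY96}. The cover ensures that there are only $\poly(k)$ terminals and $\poly(k)$ units of demand.

\begin{lemma}\label{lem:small}
Let $v,\phi,s$ be given with $k=\phi s\ge1$ and $\pi(v)\le s$. A deterministic local algorithm either returns an $\OO(\phi\log k)$-sparse set $X$ with $\pi(X)\le6s$, or returns nothing. It returns a set whenever $v$ lies in a $\phi$-tight set of weight at most $s$. Its running time is $\OT(sk^{\OO(1)})$ if $\pi=\deg$, and $\OT(qsk^{\OO(1)})$ if $\pi\equiv1$ and $G$ is a union of $q$ forests.
\end{lemma}

\begin{proof}
Compute $A$ by Lemma~\ref{lem:kernel} with $\alpha=4$ and $\beta=2$. If $A=\emptyset$, return nothing. If $A=V$ and $\pi(V)\le4s$, return $V$. Otherwise form $H$ by contracting $\overline A$ to a root $r$ of weight $4s$; if $A=V$, take $H=G$ with any root. The total weight of $H$ is at least $4s$ and at most $\OO(sk^2)$, and $H$ has $m_H\le m^*$ edges.

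Apply Lemma~\ref{lem:sample} with $\tau=1/(Dk\phi)$, where $D\ge8$ is a large constant. There are $t=\OO(Dk^4)$ terminals. If $v$ lies in a tight set as in the statement, then the set $W$ of Lemma~\ref{lem:kernel} has $|w(W)-\pi(W)|\le\pi(W)/2$. Thus
\begin{equation}\label{eq:W}
0<w(W)\le2s\qquad\text{and}\qquad\delta(W)\le8\phi\,w(W).
\end{equation}

\emph{Finding a metric.} Given positive edge lengths $\ell$, view each edge as a segment of that length. For a point $p$, let $\rho(p)$ be the least radius at which the closed ball around $p$ has $w$-weight at least $4s$. The function $\rho$ is $1$-Lipschitz. We seek lengths with
\begin{equation}\label{eq:metric}
\sum_e\ell_e\le50\phi\sum_uw(u)\rho(u).
\end{equation}
Start with $\ell\equiv1$, let $\Lambda=50\phi\,w(V(H))=\OO(k^3)$, and perform up to $R=\lceil\Lambda\ln(2m_H)\rceil$ rounds. In each round, stop if \eqref{eq:metric} holds. Otherwise each terminal $u$ sends $50\phi\,w(u)$ units along shortest paths to the terminals within distance $\rho(u)$, in proportion to $w$. Let $f_e\le\Lambda$ be the resulting load of $e$, and multiply $\ell_e$ by $1+f_e/\Lambda$.

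Suppose that we never stop. In each round $\sum_e\ell_ef_e\le\sum_e\ell_e$, so at the end $\sum_e\ell_e\le m_H\exp(R/\Lambda)$. Since $1+x\ge2^x$ on $[0,1]$, the average load of each edge over the rounds is at most $2/\ln2<3$. On the other hand, if $W$ satisfies \eqref{eq:W}, then in every round at least half of the flow sent from $W$ ends outside $W$. This gives $25\phi\,w(W)\le3\delta(W)\le24\phi\,w(W)$, which is impossible. So if we never stop, we may return nothing.

\emph{Rounding.} Assume \eqref{eq:metric}. For an integer $i$, let $T_i$ be the set of terminals with $\rho\in[2^i,2^{i+1})$. Let $U_i$ be the set of points within distance $2^{i-1}$ of $T_i$, and let $|U_i|$ be its total length. On $U_i$ we have $2^{i-1}\le\rho<5\cdot2^{i-1}$, so each point lies in at most three of these sets. Therefore $\sum_i|U_i|\le300\phi\sum_i2^iw(T_i)$. Choose $i$ with $T_i\ne\emptyset$ and $|U_i|\le300\phi\,2^iw(T_i)$.

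Apply region growing~\cite{GVY96} to $T_i$. That is, while a terminal of $T_i$ remains, remove from the remaining graph a ball of radius less than $2^{i-1}$ around it. The radius can be chosen so that the number of newly cut edges is at most $\OO(2^{-i}\log t)$ times the sum of $|U_i|/t$ and the length inside the ball. The balls are disjoint parts of $U_i$. So their vertex sets $X_1,X_2,\dots$ cover $T_i$ and satisfy
\[
\sum_j\delta(X_j)=\OO(2^{-i}\log t)\,|U_i|=\OO(\phi\log t)\sum_jw(X_j).
\]
Hence one of them, $X$, has $\delta(X)=\OO(\phi\log t)\,w(X)$. Its radius is less than the value of $\rho$ at its centre, so $w(X)<4s$. In particular $X$ avoids the contracted vertex.

We have $\tau\delta(X)=\OO\big(\log(Dk)/(Dk)\big)\,w(X)\le w(X)/2$ when $D$ is large enough. So $w(X)/2\le\pi(X)\le6s$, and $X$ is $\OO(\phi\log k)$-sparse.

After the cover, the algorithm performs $\OO(Rt)$ shortest-path computations on $H$. The time bounds follow from the bounds on $m^*$ in Theorem~\ref{thm:cover}.
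\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Let $S$ be feasible with $\delta(S)=k$.

(a) Suppose that we know the powers of two $\bar k\in[k,2k)$ and $\bar s\in[|S|,2|S|)$. Put $\bar\phi=4\bar k/\bar s$, so that $2k/|S|\le\bar\phi\le8\phi$. Let $q=D\bar k^2$ for a large constant $D$. In linear time, the algorithm of Nagamochi and Ibaraki~\cite{NI92} finds a subgraph $G'$ that is a union of $q$ forests and satisfies $\delta_{G'}(X)\ge\min\{\delta_G(X),q\}$ for all $X$.

By Lemma~\ref{lem:tight} with $\lambda=2$, at least $\bar s/4$ vertices of $S$ form a $\bar\phi$-tight set of $G'$. Run Lemma~\ref{lem:small} in $G'$ with parameters $\bar\phi,\bar s$ from $\OO((n/\bar s)\log n)$ random seeds. This takes time $\OT(n\bar k^{\OO(1)})$. With high probability, some run returns a set $X$ with $|X|\le12s$ and $\delta_{G'}(X)=\OO(\bar\phi\log\bar k)|X|$. This cut-size is $\OO(\bar k\log\bar k)<q$, so $\delta_G(X)=\delta_{G'}(X)$.

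To remove the assumption, try $\bar k=1,2,4,\dots$ in order. For each value, try all powers of two $\bar s<2s$ with $\bar\phi\le8\phi$. Stop at the first output.

(b) Run (a) only for $\bar k\le2k_0$, where $k_0=n^{1/\log\log n}$. This takes time $m^{1+o(1)}$ and suffices if $k\le k_0$. Also run the following algorithm, and return the sparser of the two outputs.

Agassy, Dorfman and Kaplan~\cite{ADK25} (see also~\cite{HMR25}) compute in time $\OT(m)$ a weighted tree $T$ with $V\subseteq V(T)$ and the following property, with high probability. For every $X\subseteq V$, the cheapest cut of $T$ that separates $X$ from $\overline X$ has weight between $\delta(X)$ and $\Gamma\delta(X)$, where $\Gamma=\OO(\log^2n\log\log n)$.

The tree $T$ can be assembled from its edges by a binary hierarchy of merges of depth $d=\OO(\log n)$, in which each piece shares at most two nodes with the rest of $T$~\cite{AHLT05}. Assign each vertex of $V$ to one incident tree edge. The \emph{size} of a $0/1$ labelling of a piece is the number of vertices assigned to the piece that have label $1$. Group the positive sizes by powers of $1+\frac1{2d}$, and put size $0$ in a group of its own.

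Going up the hierarchy, combine all compatible pairs of stored labellings of the two children. Keep a cheapest result for each size group and each labelling of the shared nodes. With labellings stored by pointers, this takes near-linear time. By induction, for every labelling of $T$ there is a stored one that is no more expensive and whose size differs by a factor of at most $(1+\frac1{2d})^d\le2$.

So among the stored labellings we find a set $X$ with $|S|/2\le|X|\le2s$ and tree cost at most $\Gamma k$. Hence the stored labelling of size between $1$ and $2s$ with the least ratio of cost to size gives a $2\Gamma\phi$-sparse set. If $k>k_0$, then $\log n=\OO(\log k\log\log k)$, and so $\Gamma=\OO(\log^2k\,(\log\log k)^3)$.
\end{proof}

\subsection{Replacing $n$ by $k$ in approximation ratios}

We need the edge version of the cut-covering lemma of Kratsch and Wahlstr\"om.

\begin{theorem}[\cite{KW20}]\label{thm:kw}
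Given a multigraph and a set of terminals of total degree $c$, one can find in randomized polynomial time a set $Z$ of $\OO(c^3)$ edges such that, for every bipartition of the terminals, $Z$ contains a minimum edge cut between the two parts.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $\eps'$ be a small constant multiple of $\min\{\eps,1\}$. Let $S$ be an optimal set in case (a), and a feasible set with $\delta(S)=k$ in case (b). By trying all possibilities and keeping the best valid output, we may assume that we know $k$, the size $s^*=|S|$, and a vertex $v$ of a $\phi^*$-tight subset of $S$, where $\phi^*=k/s^*$. Apply Lemma~\ref{lem:kernel} with $\alpha=1+\eps'$ and $\beta=2+2/\eps'$ to obtain $A$.

We now define a graph $H$ and a set $W$.
\begin{itemize}
\item In case (a), if $|A|\le n/2$, then the extraction step gives a $(1+\eps')$-approximation and we are done. Otherwise $n=\OO(s^*k^\beta)$, and we let $H=G$ and $W=S$.
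\item In case (b), contract $\overline A$, if it is non-empty, to a root $r$ of weight $1$. Let $H$ be the result, and let $W$ be the set from Lemma~\ref{lem:kernel}.
\end{itemize}
In both cases $H$ has $\OO(s^*k^\beta)$ vertices, $W$ is $(1+\eps')\phi^*$-sparse, $|W|\le s^*$ and $\delta(W)\le2k$.

Apply Lemma~\ref{lem:sample} with $\tau=1/(Dk\phi^*)$, for a large constant $D$. This gives $t=\OO(Dk^{\beta+2})$ terminals, and $w(W)\in(1\pm\eps')|W|$. Attach a new pendant vertex to each terminal by $2k+1$ parallel edges, and apply Theorem~\ref{thm:kw} to the pendant vertices. Then delete the pendant vertices, contract all edges of $H$ outside $Z$, and add up the weights $w$ of merged vertices. The resulting graph $H'$ is connected, so it has $N=\OO((tk)^3)\le(2k)^C$ vertices for a suitable constant $C$.

Consider the bipartition of the pendant vertices induced by $W$. The set $Z$ contains a minimum cut for it, of size at most $\delta(W)\le2k$. Such a cut separates no pendant vertex from its terminal. Hence $H'$ has a set $W'$ that contains the same terminals as $W$ and has $\delta(W')\le\delta(W)$. Its weighted sparsity is at most $(1+\OO(\eps'))\phi^*$, and its weight is at most $(1+\eps')s^*$. In case (a), its complement has weight at least $(1-\eps')s^*$. In case (b), it avoids the terminal $r$, and we raise the weight of $r$ so much that no admissible output contains it.

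Run the assumed algorithm on $H'$, in case (b) with the sparsity and weight bounds just stated. It returns a set $X$ with
\[
\delta(X)\le(1+\OO(\eps'))\,g(N)\,\phi^*\,w(X).
\]
In case (a) the same bound holds for the complement of $X$, and in case (b) we have $w(X)\le(1+\eps')Bs^*$. Undoing the contractions gives a set of $G$ with the same cut-size. Since $g(N)=\OO(\log(Dk))$, a large enough $D$ ensures $\tau\delta(X)\le\eps'w(X)$. So $|X|\in(1\pm\eps')w(X)$ by Lemma~\ref{lem:sample}, and in case (a) the same holds for the complement. Both claims follow.
\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

\paragraph{Size violation $k^\eps$.} The exponent $\frac{\alpha+1}{\alpha-1}$ tends to $1$ as $\alpha$ grows, because tightness compares exits with inner edges only one to one. Is there an $(\OO_\eps(1),\OO(k^\eps))$-approximation for \SSE? This would match the size guarantee of random walks. It would also extend Corollary~\ref{cor:sc} to optimal sets with $n^{1-\eps}$ vertices.

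\paragraph{Faster local algorithms.} Theorem~\ref{thm:lower} is meaningful only for ratios close to $1$. Can a local algorithm reach conductance $\OO(\phi)$ from a typical seed in time $s^{1+\eps}\poly(1/\phi)$?

\paragraph{Vertex cuts.} Under the Strongish Planted Clique Hypothesis, Theorem~\ref{thm:main} has no analogue for vertex cuts, even if the size violation is an arbitrary function of $k$~\cite{ALLS24}. It would be interesting to determine the trade-off for vertex cuts as a function of the maximum degree.

\end{document}
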